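# Anomalous dissipation for the unforced three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct one finite-energy datum on $\mathbb R^3$ whose Navier–Stokes solutions, along a sequence of viscosities tending to zero, dissipate all but an arbitrarily small fraction of their energy before time $1$. There is no external force. The solutions are axisymmetric without swirl, unique, and smooth for $t>0$.

## 1. Introduction

Consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u(0)=u_0\quad\text{in }\mathbb R^3 .$$

**Theorem 1.** *For every $\varepsilon>0$ there are a nonzero divergence-free $u_0\in L^2(\mathbb R^3)$ and viscosities $\nu_n\downarrow0$ with the following properties.*

1. *$u_0$ is axisymmetric without swirl. Its vorticity is integrable, compactly supported away from the axis, and smooth outside two circles.*
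2. *The Leray–Hopf solution $u^n$ with viscosity $\nu_n$ is unique, is smooth for $t>0$, and satisfies the energy equality.*
3. *For every $n$,*
$$\nu_n\int_0^1\|\nabla u^n\|_{L^2}^2\,dt\ \ge\ (1-\varepsilon)\,\tfrac12\|u_0\|_{L^2}^2 .$$

**Previous results.** Abe [A] raised the possibility of a positive limiting dissipation for flows without swirl. He excluded it in a cylinder with $u\cdot n=0$, $\operatorname{curl}u\times n=0$, when $\omega_0^\theta/r\in L^q$ and $3/2\le q\le2$. In $\mathbb R^3$, Nobili–Seis [NS] proved energy conservation in the inviscid limit for one-signed vorticity of finite impulse and $q>3/2$. Bae–Chen–Kim [BCK] proved energy compactness for $\omega^\theta/r\in L^1\cap L^q$, $q\ge4/3$, with no sign condition. In two dimensions, integrable vorticity excludes anomalous dissipation (De Rosa–Park [DP]).

The known three-dimensional examples with a fixed datum use a viscosity-dependent force [BD, BCCDS, C, CP]. Without a force, Jeong–Yoneda [JY] obtained enhanced dissipation for viscosity-dependent data. To our knowledge, Theorem 1 is the first example without force whose data are fixed, or even precompact in $L^2$. By reflection symmetry it also holds in a half-space with Abe's boundary condition.

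The datum cannot be smooth and decaying in this symmetry class [UY]. The energy travels to a radius that diverges with $n$ before it is dissipated, so the proof does not apply to the torus or to bounded domains.

**Mechanism.** Two mirror-image vortex rings collide head-on. Each is a sum of nested cores with circulations $\Gamma_k$ and radii $a_k$. As a ring approaches the symmetry plane it expands, and its energy passes to the next core. We show that the transfers have summable losses and summable durations. At viscosity $a_n^2$, the energy reaches core $n$, where a moment inequality forces it to dissipate.

Colliding rings were modelled in [CGV] and studied through monotone moments in [CJ]; see [X] for recent work. We also borrow Delort's symmetrization [D], the mass iteration of [MP], energy–rearrangement confinement [BCM, M], and parabolic symmetrization [B].

## 2. Preliminaries

We take the vorticity odd in $z$. Write $x=(r,z)\in Q=(0,\infty)^2$, $\bar x=(r,-z)$, $d\mu=r\,dx$, $\langle r\rangle=1+r$ and $\omega=-\omega^\theta\ge0$. Unmarked integrals use $dx=dr\,dz$. Put $X_\phi=r^{-1}(\phi_z,-\phi_r)$. For a density $f\ge0$ on $Q$, put
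$$\psi_f=\int G_Q(\cdot,x')f(x'),\qquad u_f=X_{\psi_f},\qquad E(f)=\tfrac12\int\psi_ff=\tfrac12\int|u_f|^2d\mu ,$$
$$G_Q(x,x')=G(x,x')-G(x,\bar x')\ge0,\qquad G=\frac{\sqrt{rr'}}{2\pi}F(s),\quad s=\frac{|x-x'|^2}{rr'} .$$
Then $u=u_\omega$, and the kinetic energy is $4\pi E(\omega)$. The function $F$ is positive and decreasing, $sF'$ is bounded, and
$$F(s)=\tfrac12\log\tfrac1s+\log8-2+O(s\log\tfrac1s)\quad(s\to0).$$
This expansion may be differentiated [FS]. The Biot–Savart law gives
$$|u_{\delta_{x'}}(x)|\le C\min\big(|x-x'|^{-1},\,z'|x-x'|^{-2}\big),\qquad |u_{\delta_{x'}}(x)|\le Cr'^2|x-x'|^{-3}\ \ (r\ge2r').\tag{2.1}$$

**Symmetrization.** We have $\int fu_f\cdot\nabla\phi=-\frac12\iint N_\phi ff$, where $N_\phi$ is the derivative of $G_Q$ when both points move along $X=X_\phi$. The corresponding derivative of $G$ is
$$\frac\Sigma2G+\frac{\sqrt{rr'}}{2\pi}sF'(s)\Big(2\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}-\Sigma\Big),\qquad \Sigma=\frac{X^r(x)}r+\frac{X^r(x')}{r'} .\tag{2.2}$$
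Hence, for $\phi$ odd in $z$ and $r,r'\in[R/4,4R]$,
$$|N_\phi|\le CR\operatorname{Lip}X+C\|X^r\|_\infty\big(1+\log_+(R/|x-x'|)\big).\tag{2.3}$$
For log-Lipschitz $X$ the first term gains a logarithm. Integration by parts also gives, with $v=u_f$,
$$\begin{aligned}\int fv\cdot\nabla\phi={}&\int\Big[(\phi_{zz}-\phi_{rr}+\tfrac{\phi_r}r)v^rv^z+\phi_{rz}\big((v^r)^2-(v^z)^2\big)-\tfrac{\phi_z}r(v^r)^2\Big]\\&+\tfrac12\int_{z=0}\phi_r(v^r)^2-\tfrac12\int_{r=0}\phi_z(v^z)^2 .\end{aligned}\tag{2.4}$$

**Species.** Let $u$ be a smooth solution with $E(\omega)\le1$. A *species* is a density $f=r\xi\ge0$ solving
$$\partial_t\xi+u\cdot\nabla\xi=\nu(\Delta+3r^{-1}\partial_r)\xi,\qquad \xi|_{z=0}=0 ,$$
where $\Delta$ is the planar Laplacian. With $\mathcal A=\Delta-r^{-1}\partial_r$ we have $\mathcal A\psi_f=-rf$ and
$$\frac d{dt}\int\phi f=\int f(\partial_t+u\cdot\nabla+\nu\mathcal A)\phi$$
for $\phi$ vanishing on $\partial Q$. For $\phi\ge0$ even in $r$, this holds with $\le$.

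The integrals $\int(\xi-s)_+d\mu$, $s\ge0$, do not increase. Nash's argument, which also applies to nonnegative subsolutions, and the Feng–Šverák inequality [FS] give
$$\|\xi(t)\|_\infty\le \frac{C\int f(t')}{(\nu(t-t'))^{3/2}},\qquad \|u_f\|_\infty\le C\|\xi\|_\infty^{1/2}\Big(\int f\int r^2f\Big)^{1/4}.\tag{2.5}$$
By Cauchy–Schwarz, and by (2.4) with $\phi=r^2$,
$$\frac d{dt}\int r^2f\le C\Big(\|\xi\|_\infty\int r^2f\Big)^{1/2},\qquad \frac d{dt}\int r^2\omega\le C\|u\|_{L^2}\|\nabla u\|_{L^2}.\tag{2.6}$$
Finally, let $0\le f\le\bar Kr$ with $\bar K\ge2$. Splitting the energy integral at $|x-x'|=(\bar K\langle r\rangle)^{-2}$ gives
$$E(f)\le C(M^2\log\bar K+M/\bar K),\qquad M=\int\langle r\rangle^{0.51}f.\tag{2.7}$$

## 3. The datum and the viscous core

Take $L_1$ large and set
$$L_{k+1}=L_k^{3/2},\quad a_k=e^{-L_k},\quad\Gamma_k=L_k^{-3/4},\quad\gamma_k=\Gamma_k-\Gamma_{k+1},\quad T_k=\Gamma_k^2L_k=L_k^{-1/2}.$$
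At level $k$ we drop the index and use
$$\Lambda=e^{L^{2/3}},\quad \alpha=e^{-L^{0.67}},\quad \delta=e^{-L^{0.675}},\quad \lambda=e^{-L^{0.68}},\quad A=e^{L^{0.69}},\quad d_\dagger=ae^{L^{0.7}} .$$
Each of $\Lambda,\alpha^{-1},\delta^{-1},\lambda^{-1},A,d_\dagger/a,a^{-1}$ exceeds any fixed power of its predecessor. Note that $\Lambda_k=1/a_{k-1}$.

**Conventions.** The constants $C,c$ are absolute. We write $X\lesssim Y$ for $X\le\Lambda^CY$, and $\tilde O(Y)$ for a term of modulus $\lesssim Y$. A term is *negligible* if it is $O(a^M)$ for each fixed $M$. The symbol $o(1)$ refers to $L_1\to\infty$, uniformly in all indices. For example, $L\lesssim1$ and $\Gamma_{k+1}^{-1}\lesssim1$, while $\delta_{k+1}$ is negligible at level $k$.

Let $\Phi$ be a smooth, radial, nonincreasing probability density supported in the unit disc. Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $x_0=(1,\frac14)$, $Y_0=(\frac{r^2-1}2,z-\frac14)$, and
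$$\xi_j^*(Y)=\gamma_ja_j^{-2}\Phi(Y/a_j),\qquad \omega_j(0)=r\,\xi_j^*(Y_0)\Big(1-\chi_0\Big(\frac{|Y_0|}{4\delta_{j+1}}\Big)\Big).$$
**The datum is** $\omega(0)=\sum_j\omega_j(0)$. Since $E(\omega_j(0))^{1/2}\le CL_j^{-1/4}$, it has finite energy and satisfies assertion 1.

Fix $n\ge2$ and $\nu=\nu_n=a_n^2$. Until the last step we truncate the sum at a large $N>n$, so that the solution is smooth [UY]. All estimates are uniform in $N$. Let $\omega_j$ be the species with datum $\omega_j(0)$. At level $k$ put
$$\omega_{\ge k}=\sum_{j\ge k}\omega_j,\qquad \Gamma=\sum_{j=k}^N\gamma_j,\qquad h=\sum_{j<k}\omega_j\le\Lambda^2r .$$
We call $h$ the *halo*. For $t\le1$, (2.6) gives
$$\int r^2\omega_j\le Ca_j^{-2},\qquad\int r^2h\lesssim1,\qquad\int r^2\omega\le C/a_n.\tag{3.1}$$

**Lemma 2** (at level $n$). *Let $f=r\xi$ be a sum of species with indices $j\ge n$. Let $\gamma$ and $\xi^*$ be the corresponding sums of $\gamma_j$ and $\xi_j^*$. Put $t_0=a^{30}$.*

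*(a) For $t\le t_0$, the mass of $f$ outside $\{|x-x_0|\le3a\}$ is at most $\gamma t^2$.*

*(b) Let $R_0(t)\in[\frac14,\Lambda]$ be piecewise continuous and $\tau=\nu\int_0^tR_0$. For all $s>0$ and $t\le1$,*
$$\int(\xi-s)_+d\mu\le\int(e^{\tau\Delta}\xi^*-s)_+dY+b,\qquad b=\gamma ta^{10}+\Lambda^C\int_0^t\frac{dt'}{t'}\int_{r<R_0}(R_0-r+a)f .$$

*(c) We have $\xi\lesssim\gamma/(\nu t)$ for $t\le t_0$, and afterwards for as long as $\int_{r<1/4}f\le\gamma a^{59}$.*

*Proof.* (a) Near $x_0$, (2.1) and (2.5) give $|u|\le C(\nu t)^{-3/4}$. Use seventeen nested cutoffs between radii $2a$ and $3a$. The suprema over $[0,t]$ of the exterior masses satisfy
$$M_{i+1}\le C(a^{-5/2}t^{1/4}+t)M_i\le t^{1/8}M_i .$$

(b) Let a set $U$ have volume $v=\mu(U)\lesssim a^2$ and perimeter $P=\int_{\partial U}r$. Apply the sharp planar inequality $\sqrt{4\pi}\|\cdot\|_2\le\|\nabla\cdot\|_1$ to $\min(r^2/R_0^2,1)1_U$, in the coordinates $(r^2/(2\sqrt{R_0}),\sqrt{R_0}z)$. This gives
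$$P^2\ge4\pi R_0v-\tilde O\Big(\int_{U\cap\{r<R_0\}}(R_0-r+a)\,d\mu\Big).$$

Call the two integrals in (b) $M$ and $M^*$. Suppose $M-M^*-b$ first reaches a positive value at $(s,t)$. Since $M$ is convex in $s$, both functions are differentiable there. Their superlevel sets therefore have the same volume $v>0$. We have $v\le\pi\Lambda^2a^2$, since otherwise Gaussian decay gives $M^*\ge\gamma-\gamma ta^{10}$.

Average the diffusion inequality for $M$ against triangular approximate identities in $s$. Second differences of $M$ are bounded by those of $M^*$. The coarea formula and Cauchy–Schwarz therefore give $M_t\le-\nu P^2/M^*_{ss}$, with $P^2$ replaced by the lower bound above.

The radial solution satisfies $M^*_t=-4\pi\nu R_0v/M^*_{ss}$. Also $1/M^*_{ss}\le s/(4\pi\tau)$, because $e^{|Y|^2/4\tau}e^{\tau\Delta}\xi^*$ is radially increasing. Thus $M_t-M_t^*<b'$, a contradiction.

(c) Take $R_0=\frac14$ in (b). Then $\int(\xi-C\gamma/(\nu t))_+d\mu\lesssim\gamma ta^{10}$ at time $t/2$. Apply (2.5) to this positive part on $[t/2,t]$. ∎

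## 4. Following one core

We will attach to level $k\le n$ a centre $B=(R,d)$ with $\frac12\le R\le\Lambda$ and $d_\dagger\le d\le\frac12$. Write $y=x-B$.

Apply Lemma 2(b) to $\omega_{\ge n}$, with $R_0=1-3a_n$ for $t\le t_0$ and $R_0=R_n(t)$ afterwards. This defines $\tau$ and $b_n$. At level $k$ put
$$\xi^*=\sum_{k\le j<n}\xi_j^*+e^{\tau\Delta}\sum_{j\ge n}\xi_j^*,\qquad \theta(t)=\frac1{4\pi}\iint\Big(\log\frac8{|Y-Y'|}-2\Big)\xi^*\xi^*,$$
$$E_*=R\theta+\frac{3\Gamma^2}{8\pi}R\log R,\qquad V=\frac{\partial_RE_*}{\Gamma R},\qquad \sigma=\alpha^{1/2}(d^{-1}+|\theta'|).$$
Here $E_*$ and $V$ are the energy and speed of an ideal ring. The function $\theta$ is nonincreasing, and $\int|\theta'|dt\lesssim1$.

Let $u_B=\Gamma u_{\delta_B}$. Let $v$ be the sum of $u_h$ and the mirror part of $u_B$. Define
$$\tilde\beta=B'+(0,V)-v(B),\qquad J_0=\int\min(|y|,d)\,\omega_{\ge k}+d\Big(\Gamma-\int\omega_{\ge k}\Big).$$
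Integrating the difference of kernels gives
$$\int_{|y|\le d/4}|u_{\omega_{\ge k}}-u_B|\lesssim J_0+a.\tag{4.1}$$

The next lemma constructs almost invariant curves around the core. It uses only that the halo is bounded.

**Lemma 3.** *On $a^4\le|y|\le\Lambda\min(d,\delta)^{7/4}$ there is a function $\ell=\log(R^{1/2}|y|)+o(1)$, determined smoothly by $B,\theta,h$, with $|\nabla\ell|+|\partial_B\ell|\lesssim|y|^{-1}$ and $|\nabla^2\ell|\lesssim|y|^{-2}$, such that*
$$\big|(\partial_t+u\cdot\nabla)\ell-(u_{\omega_{\ge k}}-u_B)\cdot\nabla\ell\big|\le\frac\sigma4+\tilde O\Big(\frac{|\tilde\beta|+\alpha^{-C}(J_0+a)}{|y|}\Big).$$

*Proof.* Terms containing $\tilde\beta$ are $\tilde O(|\tilde\beta|/|y|)$, and we omit them. Set
$$\ell_0=-\frac{2\pi}{\Gamma R}\Big(\Gamma G(x,B)-\frac V2(r^2-R^2)\Big)+\frac32\log R+\log8-2 .$$
Then $\ell_0=\log(R^{1/2}|y|)+\tilde O(|y|)$. The bracket is the stream function of the free ring in its own frame. Therefore
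$$(\partial_t+(u_B+u_h)\cdot\nabla)\ell_0=\frac{(v(x)-v(B))\cdot y}{|y|^2}+\frac{v^r(B)}{2R}+\tilde O\Big(\frac{|y|}{d^2}+|y||\theta'|\Big).$$
The relative velocity is
$$u_B+u_h-B'=\Omega(y)y^\perp+\tilde O(1+|y|/d^2),\qquad \Omega(y)=\Gamma/(2\pi|y|^2).$$
Let $\partial_\vartheta^{-1}$ denote the mean-zero angular primitive of the mean-free part of a function. Put $\hat d=\frac18(d^{-1}+\delta^{-1})^{-1}$. Split $v=v_1+v_2$, where $v_2$ is the free-space velocity of $\chi_0(|y|/\hat d)h$.

*The smooth part.* Near $B$ we have $|\nabla v_1|\lesssim d^{-2}$ and $|\nabla^2v_1|\lesssim d^{-2}\hat d^{-1}$. Since $\int h|u|\lesssim1$, the time derivative of $\nabla v_1$ at fixed $y$ is $\tilde O(d^{-4}+\hat d^{-3})$.

Let $w_1=(v_1(x)-v_1(B))\cdot y/|y|^2$. Since $\operatorname{div}v_1=-v_1^r/r$, its angular mean is $-v_1^r(B)/(2R)+\tilde O(|y|/d^2)$. The corrector $\ell_1=-\Omega^{-1}\partial_\vartheta^{-1}w_1$ thus cancels the contribution of $v_1$ up to
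$$\tilde O\big(|y|d^{-2}+|y|^2(d^{-4}+\hat d^{-3})\big).$$

*The nearby halo.* Up to $\tilde O(\hat d)$, the contribution of $v_2$ is
$$\int U(y,y')\chi_0(|y'|/\hat d)h(B+y')\,dy',\qquad U=\frac{y}{2\pi|y|^2}\cdot\Big(\frac{(y-y')^\perp}{|y-y'|^2}+\frac{y'^\perp}{|y'|^2}\Big).$$
The kernel $U$ is invariant under simultaneous rotation and has zero angular mean. Let $\zeta_\alpha$ be a cutoff that vanishes within distance $\alpha$ of $\{0,1\}$ and equals $1$ beyond distance $2\alpha$. Inserting $\zeta_\alpha(|y'|/|y|)$ changes the integral by $\tilde O(\alpha)$. Put
$$\ell_2=\int\tilde U(y,y')h(B+y')\,dy',\qquad \tilde U=-\frac{\chi_0(|y'|/\hat d)\,\zeta_\alpha(|y'|/|y|)}{\Omega(y)-\Omega(y')}\,\partial_\vartheta^{-1}U .$$
We have $|\tilde U|\lesssim\alpha^{-C}|y|^2(|y|+|y'|)^{-2}$. A derivative in $y$ costs $\alpha^{-C}/|y|$, and one in $y'$ costs $\alpha^{-C}/(|y|+|y'|)$.

Differentiate $\ell_2$ using the equation for $h$. The two rotations cancel the remaining integral exactly. By (4.1), the other velocities and viscosity contribute
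$$\alpha^{-C}\tilde O\big(|y|+|y|^2/d^2+(J_0+a)/|y|\big).$$

Take $\ell=\ell_0+\ell_1+\ell_2$. The errors without $J_0+a$ total $\tilde O(\alpha+\alpha^{-C}\delta^{1/2}(d^{-1}+|\theta'|))$, which is at most $\sigma/4$. ∎

**The centre and the deficit.** Define $\rho(t)$ by
$$\rho(0)=\delta^{7/4},\qquad \rho'/\rho=-\sigma-d^{-3}\log_+(\rho d^{-7/4}).$$
Let $\chi_{\rm in}=\chi_0(\ell-\log\rho)$, extended by $1$ inside and $0$ outside. Let $\chi_{\rm out}=1-\chi_0(|x|-\Lambda^3(1+t))$. We assign the halo that comes too close, or goes too far, to the core:
$$g=\omega_{\ge k}+(\chi_{\rm in}+\chi_{\rm out})h,\qquad e=\omega-g,\qquad m=\int(\chi_{\rm in}+\chi_{\rm out})h .$$
The field $u_e$ is bounded and log-Lipschitz, with constants $\lesssim1$.

The weak equation for $g$ has the extra terms $\int\phi q+2\nu\int h\nabla(\chi_{\rm in}+\chi_{\rm out})\cdot\nabla\phi$, where
$$q=q_{\rm in}+q_{\rm out},\qquad q_\bullet=h(\partial_t+u\cdot\nabla+\nu\mathcal A)\chi_\bullet .$$
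The second extra term is $\tilde O(a)$ in every use below. Also $m'\le\int q$.

Define $B$ by
$$\int\Xi\,\chi_0(|y|/d)\,g=0,\qquad \Xi=\Big(\frac{r^2-R^2}{2R},\ \Big(\frac rR\Big)^{1/2}(z-d)\Big).\tag{4.8}$$

Let $\chi$ be a product cutoff, even in $z$, equal to $1$ on $[\frac18,4\Lambda]\times[-1,1]$ and supported in $[\frac1{16},5\Lambda]\times[-2,2]$. Choose it nondecreasing in $k$. Let $\bar\psi_e$ be the mollification of $\psi_e$ at scale $a^{10}$. Define
$$H^0=E_*-\tfrac12\Gamma^2G(B,\bar B),\quad H(t,B)=H^0+\Gamma\bar\psi_e(t,B),\quad \mathcal E=E(\chi g)+\int\chi\psi_eg,\quad D=H-\mathcal E .$$
With $\mathcal L=\log(d/a)\ge L^{0.7}$, we have
$$H^0\ge c\Gamma^2R\mathcal L,\qquad R\,\partial_RH^0=H^0+O(\Gamma^2R).$$

Let $g_c=g1_{|y|\le d/4}$, $g_s=g-g_c$ and $\Gamma_c=\int g_c$. Put
$$J=\int\min(|y|,d)g+d\Big(\Gamma-\int\omega_{\ge k}\Big),\qquad\eta=J/d,\qquad Z=\int\varphi g_s .$$
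Then $J_0\le J$, $\int g_s\le4\eta$ and $-m\le\Gamma-\Gamma_c\le4\eta$.

The weight $\varphi=\kappa(r)\zeta(z)$ is chosen as follows.

- $\kappa=r^{1/2}$ on $[\frac18,4\Lambda]$. Its exponent $p=r\kappa'/\kappa$ lies in $(0,\frac34]$ and satisfies $|rp'|\le Cp$. It equals $r^2$ near $0$, is nondecreasing, and equals $\frac34$ for $r\ge8\Lambda$.
- $\zeta$ is concave, equals $z$ on $[0,c_0]$, is constant beyond $2c_0$, and satisfies $\zeta''^2\le C\zeta'$. Here $c_0$ is a small absolute constant.

**The bootstrap.** Level $k$ *waits* until the first time $t_k'$ at which $d=\delta$. It then *runs* until the first time $t_k''$ at which $d=d_\dagger$. It is *active* on $[0,t_k'']$. For $t\le1$ we assume, for all active levels,
$$\begin{gathered}\tfrac12\le R\le\Lambda,\quad d\le\tfrac12,\quad\rho\le3\min(d,\delta)^{7/4},\quad J+d|D|+dm\le Aa;\\ \text{waiting:}\quad\rho\ge\delta^{9/5},\quad\Gamma-\int_{|y|\le\Lambda\lambda}\omega_{\ge k}\le a^{60};\\ \text{running:}\quad\rho\ge d^{9/5},\quad d\le\delta/\alpha,\quad Z\le Aa .\end{gathered}\tag{H}$$

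Initially $B=x_0+O(a)$, $m=0$ and $J+|D|\lesssim a$, because the holes in the $\omega_j(0)$ are negligible. Under (H), the $B$-derivative of (4.8) is $-\Gamma(\mathrm{Id}+o(1))$. The implicit function theorem and the differential equations for $\tau$ and the $\rho_k$ therefore define all these objects for as long as (H) holds. We will improve every inequality in (H).

## 5. Estimates under (H)

For $k<n$, call $\{|x-B_{k+1}|\le2\Lambda_{k+1}\lambda_{k+1}\}$ the *deep disc*. While level $k+1$ waits, this disc carries mass at least $\Gamma_{k+1}/2$. It therefore lies within $\tilde O(J+a)$ of $B$. By continuity, **all deeper levels are waiting while level $k$ is active**.

For $k=n$, the deep disc is $\{|x-x_0|\le3a\}$ if $t\le t_0$, and is empty afterwards. Lemma 2(c) and the maximum principle give $\omega_{\ge n}/r\le\Lambda_n^C/(\nu\min(t,t_n'))$. We show in §8, using only the waiting phase of level 1, that every run starts after time $1/\Lambda_1$.

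Let $K(x,x')=1+|\log|x-x'||$ for $|x|,|x'|\le\Lambda^4$, and $K=0$ otherwise.

**Lemma 4.** *We have $\iint K\omega\omega\lesssim1$ and $\iint\min(|y|,d)\,K\,g(x)\omega(x')\lesssim J+a$. If $f\le g$ has mass $M$ and vanishes on the deep disc, then for $|x|\le\Lambda^4$, up to negligible terms,*
$$\int Kf\lesssim M,\qquad\int\frac{f(x')}{|x-x'|}\lesssim\frac{M^{1/2}}{at^{1/2}} .$$

*Proof.* The first bound follows from $\|\omega_j/r\|_\infty\le C\gamma_ja_j^{-2}$ and $\sum\gamma_jL_j^{1/2}\le1$.

A planar density of mass $M$ bounded by $\bar K$ has potentials $O(M\log(2+\bar K/M))$ and $O((M\bar K)^{1/2})$ for the two singularities. Outside the deep disc, each $\omega_j$ with $k<j<n$ has mass at most $a_j^{60}$. For $k<n$, the corresponding mass of $\omega_{\ge n}$ is at most $t^2$ before $t_0$ and $a_n^{60}$ afterwards. All these parts have negligible potentials. Applying the same two bounds to the remaining density proves the last assertion.

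For the second bound, use $|y|\lesssim J+a$ on the deep disc. Off that disc, apply the last assertion to $\min(|y|,d)g$. ∎

By (H), $b_n\le a_n^{1/2}$, which is negligible at levels $k<n$. Set $b=b_n$ if $k=n$, and $b=0$ otherwise. Put
$$S=a+m+b+J+\eta^2+\min(Z,\eta).$$
The map $Y=(\frac{r^2-R^2}{2\sqrt R},\sqrt R(z-d))$ sends $\mu$ to Lebesgue measure. Define
$$\mathcal N=\iint\log_+\frac{|Y-Y'|}{\Lambda a}\,g_cg_c+\Gamma(\Gamma-\Gamma_c)_+\mathcal L .$$

**Lemma 5.** *We have*
$$\tfrac12\iint Gg_cg_c=E_*-D-\tfrac12(\Gamma^2-\Gamma_c^2)G(B,\bar B)+O(\Gamma R\eta)+\tilde O(S-b),\tag{5.1}$$
$$D\ge cR\mathcal N-C\Gamma R\eta-\tilde O(S),\tag{5.2}$$
$$J\le C\Gamma^{-1}\iint|x-x'|g_cg_c+Cd\big((\Gamma-\Gamma_c)_++m\big),\tag{5.3}$$
$$D\ge c\Gamma R\mathcal L\eta-\tilde O(S+a/d).\tag{5.4}$$

*Proof.* If $|x-B|\ge d/4$ and $|x'-B|\le d/8$, the maximum principle gives $G_Q(x,x')\le CR$. By Lemma 4,
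$$E(\chi g)=E(g_c)+O(\Gamma R\eta)+\tilde O(\eta^2+a).$$
The mirror kernel has gradient $O(R/d)$ on the support of $g_c$. Also $|\nabla\psi_e|\lesssim1$ and $\psi_e\lesssim z$ on $\operatorname{supp}\chi$. These facts give (5.1).

On the support of $g_c$,
$$G=\frac R{2\pi}\Big(\log\frac{8R^{3/2}}{|Y-Y'|}-2\Big)+\tilde O\big((|y|+|y'|)K\big).$$
The error integrates to $\tilde O(J+a)$. Write
$$\log\frac1s=\log_+\frac{\Lambda a}s+\log\frac1{\Lambda a}-\log_+\frac s{\Lambda a}.$$

By Lemma 2(b), the mass of $\omega_{\ge k}$ on a set of $\mu$-measure $v$ exceeds that of $\xi^*$ on the centred disc of area $v$ by at most $b_n$. Riesz's rearrangement inequality therefore bounds the contribution of the first term by its value for $\xi^*$, up to $\tilde O(a+m+b)$. The potential multiplying $b_n$ here is $O(L_n+|\log t|)$, and $b_n\le ta_n^9$ for $t\le t_0$.

For $\xi^*$ the third term is negligible. Combining these facts with (5.1) gives (5.2).

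By (4.8), $|\int\Xi g_c|\le Cd\int g_s$. Since $\Xi$ is bi-Lipschitz on $|y|\le d/4$, (5.3) follows. On that set,
$$|x-x'|\le C\Lambda a+Cd\mathcal L^{-1}\log_+\frac{|Y-Y'|}{\Lambda a}.$$
Thus $\Gamma\mathcal L\eta\le C\mathcal N+\tilde O(a/d+m)$, which gives (5.4). ∎

**Lemma 6.** *We have $B'=(\Gamma R)^{-1}(H_d,\,-H_R+D/R)+\beta$, where*
$$|\beta|\le C\eta/d+\tilde O\big(\eta+(a+m)/d+\rho\|q_{\rm in}\|_1\big).$$

*Proof.* Differentiate (4.8). For $\phi=r^2$, the kernel (2.2) vanishes.

For $\phi=r^{1/2}(z-d)$ we have $X^r(B)=R^{-1/2}$ and $\nabla X(B)=-\frac12R^{-3/2}\mathrm{Id}$. So (2.2) equals $R^{-3/2}(G+\frac{3R}{4\pi})+\tilde O((|y|+|y'|)K)$. By (5.1), the free self-interaction of $g_c$ contributes
$$-R^{-1/2}(\partial_RE_*-D/R)+O(\Gamma R^{-1/2}L\eta)+\tilde O(S-b).\tag{5.5}$$

The mirror field of $g_c$ and the field $u_e$ give the other terms of $\nabla H$. The remaining errors in the derivative of (4.8) are as follows.

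- Freezing these two fields at $B$ costs $C\Gamma\eta/d+\tilde O(\eta+(a+m)/d)$.
- Pairs involving $g_s$ cost $C\Gamma\eta/d+\tilde O(\eta+a)$, by (2.1), (2.3) and Lemma 4.
- Viscosity costs $\tilde O(a)$, and the source costs $\tilde O(\rho\|q_{\rm in}\|_1)$.

The coefficient of $B'$ is $-\Gamma\,\mathrm{Id}+O(\eta+m)$. Inverting it proves the lemma. ∎

**Lemma 7.** *We have*
$$\|q_{\rm in}\|_1\lesssim\rho|\rho'|+\frac{Aa}\rho,\qquad\|q_{\rm in}^+\|_1\lesssim \frac{Aa}\rho,\qquad\|q_{\rm out}^+\|_1\lesssim a^2+\int_{|y|>d/4}\zeta\,\omega_{\ge k}.$$
*While waiting, $m+\int_0^t\|q\|_1\lesssim a^2$. The upper bound on $\rho$ in (H) is strict.*

*Proof.* The velocity at $B$ of $(\chi_{\rm in}+\chi_{\rm out})h$ is $\tilde O(m+\min(\rho,m^{1/2}))$. Hence
$$|\tilde\beta|\lesssim Aa/d^2+\min(\rho,m^{1/2})+\rho\|q_{\rm in}\|_1 .$$
Insert this in Lemma 3. The middle term is absorbed by $\sigma$: use $\rho$ when running and $m^{1/2}$ when waiting. The support of $\nabla\chi_{\rm in}$ has area $\lesssim\rho^2$, so (4.1) gives the first bound.

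The term $\rho'/\rho\le-\sigma$ contributes negatively to $q_{\rm in}$. It absorbs $\sigma/4$ and the error $\tilde O(\rho|\rho'|)$. This gives the second bound.

While waiting, on $\operatorname{supp}\nabla\chi_{\rm in}$ the field $u_{\omega_{\ge k}}-u_B$ is $\tilde O(Aa/\rho^2)$, plus a field of $L^1$ norm $\lesssim a^{60}$. All pointwise errors are then absorbed. Only this last field and viscosity remain, so $\|q_{\rm in}^+\|_1\lesssim a^2$.

The outer cutoff moves at speed $\Lambda^3$. On its transition region, $h$ and $g_c$ induce speed at most $C\Lambda^{5/2}$. The $L^1$ norm of $u_{\delta_{x'}}$ there is $\lesssim\zeta(z')+a^2$, by (2.1). This gives the third bound. The waiting estimate now follows from $m\ge0$ and $m'\le\int q$.

Finally, $|d'|\lesssim d^{-1}+\rho^2|\rho'|$. If $\log(\rho d^{-7/4})=1$, then $d\le\delta$ and $|\rho'|/\rho\ge d^{-3}$. So $\rho d^{-7/4}$ is decreasing at such times. ∎

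Put $w=t^{-1/2}+|\theta'|+(t+t_0)^{-1}$ if $k=n$. If $k<n$, multiply the last term by $a_n^{1/2}$. Then $\int w\,dt\lesssim1$ and $w\lesssim1/t$.

**Lemma 8.** *We have $H_t(t,B)-\mathcal E'\lesssim\mathcal R$, where*
$$\mathcal R=(J+a)/\rho+w\,(\eta+m+b+a+\eta^{5/2}/a)+\|q\|_1 .$$
*For $|B_*-B|\le d/2$, we also have*
$$|H_t(t,B_*)-H_t(t,B)|\lesssim|B_*-B|(\rho^{-1}+w)+\|q\|_1+a,\qquad |H_t|\lesssim w+\|q\|_1 .$$

*Proof.* With $\Psi=\chi(\psi_{\chi g}+\psi_e)$,
$$\mathcal E'=\int g\,u\cdot\nabla\Psi+\int\chi g\,\partial_t\psi_e+\int\Psi q+\nu\int g\mathcal A\Psi+\tilde O(a).$$

*Transport.* The cubic term in $g$ has as its kernel the symmetrization of
$$u_{\delta_{x_3}}(x_1)\cdot\nabla_{x_1}\big[\chi(x_1)\chi(x_2)G_Q(x_1,x_2)\big].$$
The expression $u_{\delta_{x_3}}\cdot\nabla G_Q(\cdot,x_2)$ is antisymmetric in $x_2,x_3$. So the kernel vanishes if all three points lie in $\{\chi=1\}$.

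If one point is at distance at least $1/100$ from the others, (2.3) bounds the kernel by $\tilde O(1+K)$, with $K$ evaluated at the remaining pair. Otherwise the three points contribute only if they all belong to $g_s$. Antisymmetry then produces a factor $\chi(x_2)-\chi(x_3)$ in the most singular terms. The kernel is thus bounded by a sum of terms $\tilde O(K(x_i,x_j)/|x_i-x_l|)$ with $i,j,l$ distinct. By Lemma 4, the total is $\tilde O(\eta+wa+w\eta^{5/2}/a)$.

The transport terms involving $e$ also cancel when all points lie in $\{\chi=1\}$. By the log-Lipschitz form of (2.3), they contribute $\tilde O(\eta+a)$.

*The moving halo.* We have $\partial_t\psi_e=T-\psi_q+\tilde O(a)$, where
$$T(x)=\int e\,u\cdot\nabla_{x'}G_Q(x,x')\,dx' .$$
By (2.1), $|T|\lesssim1+\int K\omega$. Since $e$ vanishes for $|y|\le c\rho R^{-1/2}$, we also have $|\nabla T|\lesssim1/\rho$ on $|y|\le\rho/\Lambda$. Lemma 4 gives
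$$\int\chi gT-\Gamma T(B)=\tilde O\big((J+a)/\rho+\eta+m\big).$$

All terms containing $q$ are $\tilde O(\|q\|_1+wa)$. To see this, split the logarithmic kernel at a high fixed power of $a$, and use $|q|\le a^{-C}(w+|u|)$ on the near part. Mollifying these bounds gives the last two assertions.

*Viscosity.* Up to $\tilde O(wa)$, the viscous term is $-\nu\int\chi^2r^2\xi^2d\mu$, where $\xi=\omega_{\ge n}/r$.

Let $k=n$. Integrating Lemma 2(b) in $s$ gives
$$\int\xi^2d\mu\le\int(\xi^*)^2+2b\|\xi\|_\infty,\qquad\text{and}\qquad \nu R_0\int(\xi^*)^2=-\theta' .$$
For $t\le t_0$, Lemma 2(a) shows that replacing $r^2$ by $R_0^2$ costs $\tilde O(wa)$, and $|R-R_0|\lesssim J+a$. For $t>t_0$, the replacement costs $\tilde O(\eta/t)$. Thus
$$\nu\int\chi^2r^2\xi^2d\mu\le-R\theta'+\tilde O(w(\eta+b+a)).$$
This inequality at level $n$ implies the same inequality at level $k<n$. Indeed $\chi_k\le\chi_n$, $|R_n-R|\lesssim J+a$, and $\theta_k'-\theta_n'$ is negligible. Since $H_t=R\theta'+\Gamma\partial_t\bar\psi_e$, the lemma follows. ∎

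## 6. Waiting

**Proposition 9.** *While level $k$ waits, the waiting conditions in (H) hold strictly, and*
$$J+Z\lesssim a,\qquad m\lesssim a^2,\qquad|D|+b\lesssim\delta^{-C}a .$$

*Proof.* *The radius $\rho$.* Lemmas 6 and 7 give $|d'|\lesssim1+\rho^3|\theta'|$. So $d\ge1/8$ up to a time $\Lambda^{-C}$, after which $|\theta'|\lesssim1$. Since $\partial_R\bar\psi_e=\tilde O(d)$, we have $d'\le-\Lambda^{-2}$ whenever $d\le\Lambda^{-C'}$. Hence $\int dt/d\lesssim1$ and $\int\sigma\,dt=o(1)$. It follows that $\rho\ge\frac12\delta^{7/4}$.

*Leakage.* For $0\le i\le100$, put
$$\Phi_i=\chi_0\Big(\ell-\log\lambda-i-\int_0^t\sigma\Big),\qquad M_i=\sup_t\Big(\Gamma-\int\Phi_i\,\omega_{\ge k}\Big).$$
Then $M_0\lesssim Aa/\lambda$. Test the equation of $\omega_{\ge k}$ with $\Phi_{i+1}$ and use Lemma 3.

On $\operatorname{supp}\nabla\Phi_{i+1}$ only the part $(1-\Phi_i)\omega_{\ge k}$ is present. There the velocity of $\Phi_i\omega_{\ge k}$ differs from $u_B$ by $\tilde O(Aa/\lambda^2)$. The outward drift $\sigma$ absorbs this and all other pointwise errors, except the one containing $\|q_{\rm in}\|_1$. That norm has time integral $\lesssim a^2$.

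The self-interaction of $(1-\Phi_i)\omega_{\ge k}$ is estimated by (2.3) and Lemma 4. Up to negligible terms we obtain
$$M_{i+1}\le\lambda^{-C}(M_i+a^2)M_i .$$
Thus $M_{100}\le a^{70}$.

*The deficit.* Let $\bar J=a+\sup J$. Lemma 2 gives $b\lesssim\bar J/\delta$. In $D'$ the Hamiltonian part of $B'$ cancels, so Lemmas 6 and 8 give
$$(D/R)'\lesssim|\beta|/\delta+\mathcal R\lesssim\delta^{-C}(w\bar J+\|q\|_1).$$
With (5.2), this yields $|D|+\mathcal N\lesssim\delta^{-C}\bar J$.

All but $\tilde O(a^2)$ of the mass lies in $|y|\le\Lambda\lambda$. Hence (5.3) gives
$$\bar J\lesssim a+\lambda\sup\mathcal N\lesssim a+\lambda\delta^{-C}\bar J .$$
Therefore $\bar J\lesssim a$.

Finally, Hölder's inequality and (3.1) bound the $\langle r\rangle^{3/4}$-moment of the part of $\omega_j$ in $g_s$ by $Ca_j^{36}$, for $k\le j<n$. The same bound with $j=n$ holds for $\omega_{\ge n}$. The moment of $\chi_{\rm out}h$ is $\lesssim a^{5/4}$. So $Z\lesssim a$. ∎

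## 7. Running

**Lemma 10.** *Suppose that $t\ge1/\Lambda$, that all deeper levels are waiting, and that the deep disc lies in $\{z<c_0/2\}$. Let $0\le f\le\omega$ with $\int\varphi f\le1$, and let $0\le e\le(1-\chi_{\rm out})h$. Then*
$$\int f\big((u_f+u_e)\cdot\nabla+\nu\mathcal A\big)\varphi\le-\Lambda^{-2}\int\langle r\rangle^{-5/4}|u_f|^2d\mu+\tilde O\Big(a+\int\varphi f\Big).$$

*Proof.* Use (2.4) with $v=u_f$. The wall term vanishes and the axis term is nonpositive. For $z\le c_0$ the integrand is
$$-\frac\kappa r\Big[(1-p)(v^r)^2+p(v^z)^2+\frac zr(rp'+p^2-2p)v^rv^z\Big].$$
Since $p\le Cr^2$, this is at most $-cp\kappa|v|^2/r$ when $c_0$ is small.

For $z\ge c_0$ the integrand is at most $Cr|v|^2$. Near the axis this uses $\zeta''^2\le C\zeta'$ and Young's inequality. By (2.1) and Minkowski's inequality,
$$\int_{z\ge c_0}|v|^2d\mu\lesssim\Big(\int\varphi f\Big)^2+E(f1_{z\ge c_0/2}).$$
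Apply (2.7) to the last term, treating each deeper level separately. Those levels contribute negligibly, by the moment bounds at the end of §6. The result is $\tilde O(a+(\int\varphi f)^2)$.

Finally, $\mathcal A\varphi\le C\varphi$. Also $|u_e\cdot\nabla\varphi|\lesssim\varphi+a$, because $u_e$ is log-Lipschitz, smooth for large $r$, and tangent to the wall. ∎

**Proposition 11.** *The run lasts a time $\lesssim\delta$, during which $R$ increases. The running conditions and the bound on $J+d|D|+dm$ in (H) hold strictly. Moreover,*
$$H^0(t'')\ge H^0(t')-L^{-2}.$$

*Proof.* *The impulse.* Put
$$I=\int\Big[\varphi-d\,\chi_0(|y|/d)\Big(r^{1/2}-R^{1/2}-\frac{r^2-R^2}{4R^{3/2}}\Big)\Big]g,\qquad \Pi=RH_R-\tfrac12dH_d .$$
Then $\Pi\ge c\Gamma^2R\mathcal L$ and
$$I=\Gamma_cR^{1/2}d+Z+O(R^{1/2}J).\tag{7.1}$$

On $|y|\le d/4$ the test function is $r^{1/2}(z-d)$ plus a linear combination of $1$ and $r^2$. So (5.5) gives the free self-interaction of $g_c$. All other effects of the correction to $\varphi$ are $\tilde O(J+a)$.

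Freezing the mirror term at $B$ costs $O(\Gamma R^{-1/2}L\eta)+\tilde O(S)$. The interaction of $g_c$ with $g_s$ has the same bound. This follows from (2.3) if the stray point has $r\in[R/4,4R]$ and $z\le c_0$. Otherwise the points are separated, and $N_\varphi=\tilde O(d)$ because $G_Q$ and $\varphi$ vanish on the wall.

Apply Lemma 10 to $g_s$, and Lemma 7 to the sources. This gives
$$I'\le-R^{-3/2}(\Pi-D)+C\Gamma R^{-1/2}L\eta+\tilde O(S+Z+Aad^{-4/5}).\tag{7.2}$$

By (H), $I'\le-\Lambda^{-2}$ and $I=(1+o(1))\Gamma R^{1/2}d$. Thus $d\lesssim\delta$, the run lasts a time $\lesssim\delta$, and
$$\int_{t'}^td^{-1}\lesssim1,\qquad\int_{t'}^td^{-9/5}\lesssim d(t)^{-4/5}.$$
The equation for $\rho$ now gives $\rho\ge\Lambda^{-C}d^{7/4}$. Lemma 7 gives $m\lesssim Aad^{-4/5}$, and Lemma 2 gives $b\lesssim Aa$. Multiplying $m'\le\int q$ by the decreasing function $I$ controls the negative part of $q$. Altogether,
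$$S\lesssim\delta^{1/6}Aa/d,\qquad\int d\,\mathcal R\,dt\lesssim\delta^{1/6}Aa .\tag{7.3}$$
Lemma 6 gives $R'>0$.

*The excess impulse.* Here $H_d=(1+o(1))\Gamma^2R/(4\pi d)$. Define the ideal height $d_*$ near $d$ by $H(t,R,d_*)=\mathcal E$, and put
$$W=I-\Gamma R^{1/2}d_* .$$
Denote evaluation at $(R,d_*)$ by a star. Then
$$\frac{d-d_*}d=(4\pi+o(1))\frac D{\Gamma^2R},\qquad\frac{H_d}{H_d^*}-1=-(4\pi+o(1))\frac D{\Gamma^2R}+\tilde O(a),$$
and $|\Pi^*-\Pi|\le C|D|+\tilde O(a)$. Differentiating the definition of $d_*$ and using Lemma 6,
$$(\Gamma R^{1/2}d_*)'=-R^{-3/2}\Pi^*\,\frac{H_d+\Gamma R\beta^r}{H_d^*}-\Gamma R^{1/2}\,\frac{H_t^*-\mathcal E'}{H_d^*}.$$
Subtract this from (7.2) and use Lemma 8:
$$W'\le\frac{\Pi}{\Gamma^2R^{5/2}}\big(-4\pi D+o(1)|D|+C\Gamma R\eta\big)+C\Gamma R^{-1/2}L\eta+\tilde O\Big(\frac{\delta^{1/6}Aa}d+d\mathcal R\Big).$$

By (5.4), the first term is at most $-c\Gamma R^{-1/2}\mathcal L^2\eta+\tilde O(S+a/d)$. Since $\mathcal L^2\ge L^{1.4}$, it absorbs the second term. Proposition 9 gives $W(t')\lesssim\delta^{-C}a$. Integrating and using (7.3), we find
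$$W\lesssim\delta^{1/6}Aa .$$
On the other hand, (7.1) gives
$$W\ge Z+(4\pi+o(1))\frac{dD}{\Gamma R^{1/2}}-CR^{1/2}J .$$
Using (5.4) again, we obtain $Z+J+d|D|+dm\lesssim\delta^{1/6}Aa$. This improves (H).

*The energy.* By Lemma 8 and the bounds above, $\mathcal E$ decreases by at most $\tilde O(\delta+A^3a/d_\dagger)$ during the run. Also $|\mathcal E-H^0|\lesssim\delta+Aa/d_\dagger$. Both quantities are $o(L^{-2})$. ∎

## 8. Proof of Theorem 1

**The position bounds.** By (5.1), $H^0=E(g_c)+o(L^{-2})\le2$. So $R\le CL^{3/2}$, which improves $R\le\Lambda$.

Let $E_0=E(\omega(0))=(1+O(L_1^{-1/4}))T_1/(4\pi)$. While level 1 waits, it has no halo, and energy gives $R\le2$. Lemma 6 gives $R\ge1-o(1)$ and $cL_1^{1/4}\le-d'\le CL_1^{1/4}$. Hence $t_1'$ is comparable to $L_1^{-1/4}$.

While level $k$ is active, all deeper centres are within $\tilde O(Aa)$ of $B_k$. It remains to control the interval between $t_k''$ and $t_{k+1}'$.

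**Passing to the next core.** After $t_k''$ put $\tilde g=\omega_{\ge k}+\chi_{\rm out}h$. At time $t_k''$ we have $\int\varphi\tilde g\lesssim d_\dagger$. As in Lemma 7, $\|q_{\rm out}^+\|_1\lesssim a^2+\int\varphi\tilde g$. Lemma 10 and Gronwall's inequality give
$$\int\varphi\tilde g(t)+\int_{t_k''}^t\!\int\langle r\rangle^{-5/4}|u_{\tilde g}|^2d\mu\,dt\lesssim d_\dagger\tag{8.1}$$
for $t\le t_k''+a^{1/10}$, provided that $t\le t_{k+1}'$ if $k<n$. This bound itself keeps the deep disc at height $o(1)$, as Lemma 10 requires.

Let $k<n$. On circles about $B_{k+1}$ with radii between $\delta_{k+1}/4$ and $\delta_{k+1}/2$, the circulation of $u_{\tilde g}$ is at least $\Gamma_{k+1}/2$. The inner integral in (8.1) is therefore at least $\Lambda^{-C}$. Hence $t_{k+1}'-t_k''\lesssim d_\dagger$.

Let $\bar R=R_k(t_k'')$. Test $\tilde g$ with a nonincreasing function of $r$ that equals $1$ below $\bar R-2/\Lambda$ and $0$ above $\bar R-1/\Lambda$. The wall term in (2.4) is nonpositive, and all other terms are $\lesssim1$. So the mass in $\{r\le\bar R-2/\Lambda\}$ stays $\lesssim Aa/d_\dagger+d_\dagger$, which is far below $\Gamma_{k+1}$. Consequently
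$$R_{k+1}(t)\ge R_k(t_k'')-3/\Lambda_k\qquad(t_k''\le t\le t_{k+1}').\tag{8.2}$$

This improves the remaining position bounds. The durations sum to $O(L_1^{-1/4})$. Thus (H) holds up to $t_n''<1/2$.

**The transfers lose little energy.** A pair of profiles with indices $i\le j$, $i<n$, contributes $\gamma_i\gamma_j(L_i+O(1))$ to $4\pi\theta$. The viscous core contributes $T_n+O(\Gamma_n^2L_{n-1}+T_{n+1})$. Hence, for $k<n$,
$$4\pi\theta_k=T_k+T_{k+1}+O(L^{-0.8}).$$
Also $4\pi H^0/R=4\pi\theta-\Gamma^2\log(1/d)+O(\Gamma^2\log L)$. Inserting $d=\delta$ and $d=d_\dagger$ gives
$$4\pi H_k^0(t_k')=R_k(t_k')\,T_k\,(1+O(L_k^{-1/4}))\qquad(k\le n),$$
$$4\pi H_k^0(t_k'')=R_k(t_k'')\,T_{k+1}\,(1+O(L_k^{-1/20}))\qquad(k<n).$$

By Lemma 8 and Proposition 9, level 1 loses at most $O(T_2)$ of its energy while it waits. Combining this with Proposition 11 and (8.2),
$$H_n^0(t_n')\ge E_0\prod_k(1-CL_k^{-1/20})=(1-o(1))E_0 .$$

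We now work at level $n$. By (5.1) and $m\lesssim a^2$, we have $E(\omega_{\ge n})\ge(1-o(1))E_0$ at time $t_n'$. Since $G_Q\ge0$, it follows that $E(h)=o(E_0)$ at that time. By (2.5) and (3.1),
$$\frac d{dt}E(h)\le\|u_h\|_\infty\int rh|u|\lesssim1 .$$
So $E(h)=o(E_0)$ persists up to time $t_n''+a^{1/10}$.

**Dissipation.** By (8.1), there is $t_*\in[t_n'',t_n''+a^{1/10}]$ at which
$$\int\langle r\rangle^{-5/4}|u_{\tilde g}|^2d\mu\le a^{0.89}.$$
Put $r_*=a^{-0.7}$. The energy of $u_{\tilde g}$ in $\{r\le r_*\}$ is then $O(a^{0.015})$.

For the exterior region we use the viscous bound $\int r^2\omega\le C/a$ from (3.1).

- The part of $\tilde g$ in $\{r\ge r_*/2\}$ has $\langle r\rangle^{0.51}$-moment at most $Ca^{-1}r_*^{-1.49}=Ca^{0.043}$. By (2.7), its energy is $O(a^{0.08})$.
- By (2.1) and Minkowski's inequality, the rest of $\tilde g$ induces a velocity of $L^2(\mu)$ norm at most $Ca^{-1}r_*^{-3/2}=Ca^{0.05}$ in $\{r\ge r_*\}$.

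Thus $E(\omega_{\ge n})\le E(\tilde g)\le Ca_n^{0.015}$ at time $t_*$. For $L_1$ large,
$$E(\omega(1))\le E(\omega(t_*))\le2E(h)+2E(\omega_{\ge n})\le\varepsilon E_0 ,\tag{8.3}$$
uniformly in $n$ and in large $N$.

**Removing the truncation.** Fix $n$. For $t\le t_0$ and $j\ge n$, Lemma 2(c) shows that the part of $\omega_j$ in $\{|x-x_0|\le3a_n\}$ induces speed at most $C_n\gamma_j\min(a_j^{-1},t^{-1/2})$. Its $L^2_tL^\infty_x$ norm is at most $C_n\gamma_jL_j^{1/2}$, which is summable in $j$.

All other contributions to $u$ are bounded on finite time intervals, by Lemma 2(a), (2.5) and (2.6). The truncated solutions are therefore bounded in $L^2(0,T;L^\infty)$ for every $T$, uniformly in $N$.

Their data converge in $L^2$, so the energy estimate for differences makes them Cauchy in $C_tL^2\cap L^2_t\dot H^1$. The limit is a Leray–Hopf solution in the Prodi–Serrin class $L^2_tL^\infty_x$. It is therefore unique, is smooth for $t>0$, and satisfies the energy equality. It inherits (8.3), and the energy equality turns (8.3) into assertion 3. ∎

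## References

[A] K. Abe, *Vanishing viscosity limits for axisymmetric flows with boundary*, arXiv:1806.04811.

[B] C. Bandle, *On symmetrizations in parabolic equations*, J. Anal. Math. 30 (1976).

[BCCDS] E. Bruè, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, *Onsager critical solutions of the forced Navier–Stokes equations*, Commun. Pure Appl. Anal. 23 (2024).

[BCK] G.-C. Bae, H. Chen, C. Kim, *Rough axisymmetric Euler dynamics: global energy compactness and kinetic passage across regularity breakdown*, arXiv:2610.06385.

[BCM] D. Benedetto, E. Caglioti, C. Marchioro, *On the motion of a vortex ring with a sharply concentrated vorticity*, Math. Methods Appl. Sci. 23 (2000).

[BD] E. Bruè, C. De Lellis, *Anomalous dissipation for the forced 3D Navier–Stokes equations*, Comm. Math. Phys. 400 (2023).

[C] A. Cheskidov, *Dissipation anomaly and anomalous dissipation in incompressible fluid flows*, preprint (2023).

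[CGV] S. Childress, A. Gilbert, P. Valiant, *Eroding dipoles and vorticity growth for Euler flows in $\mathbb R^3$: axisymmetric flow without swirl*, J. Fluid Mech. 805 (2016).

[CJ] K. Choi, I.-J. Jeong, *On vortex stretching for anti-parallel axisymmetric flows*, Amer. J. Math. (2025).

[CP] A. Cheskidov, Q. Peng, *Anomalous dissipation at Onsager-critical regularity*, arXiv:2512.24568.

[D] J.-M. Delort, *Existence de nappes de tourbillon en dimension deux*, J. Amer. Math. Soc. 4 (1991).

[DP] L. De Rosa, J. Park, *No anomalous dissipation in two-dimensional incompressible fluids*, arXiv:2403.04668.

[FS] H. Feng, V. Šverák, *On the Cauchy problem for axi-symmetric vortex rings*, Arch. Ration. Mech. Anal. 215 (2015).

[JY] I.-J. Jeong, T. Yoneda, *Vortex stretching and enhanced dissipation for the incompressible 3D Navier–Stokes equations*, Math. Ann. 380 (2021).

[M] D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv:2506.01477.

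[MP] C. Marchioro, M. Pulvirenti, *Vortices and localization in Euler flows*, Comm. Math. Phys. 154 (1993).

[NS] C. Nobili, C. Seis, *Renormalization and energy conservation for axisymmetric fluid flows*, Math. Ann. 382 (2022).

[UY] M. Ukhovskii, V. Yudovich, *Axially symmetric flows of ideal and viscous fluids filling the whole space*, J. Appl. Math. Mech. 32 (1968).

[X] *Colliding Euler vortex rings and optimal vorticity growth*, arXiv:2612.10609; *Vorticity growth beyond bounded relative vorticity for axisymmetric Euler flows without swirl*, arXiv:2610.26559.
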